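\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,float,geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ext}{\operatorname{Ext}}
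\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[The minimal model program with bounded running time]{An algorithm for the minimal model program with bounded running time in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that runs the minimal model program with scaling for klt pairs of any dimension over a computable field of characteristic zero, and we bound its running time. For a smooth variety of degree \(d\) in a fixed projective space, the number of field operations is at most doubly exponential in a power of \(d\). It is polynomial in \(d\) when the variety is of general type. The main geometric result is a lower bound, in terms of the degree, for all the nef thresholds that occur in the program.
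\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model program transforms a projective variety with mild singularities into a minimal model or a Fano fibration. Yasuda \cite[Theorem 1.1]{Yas} turned it into an algorithm for log terminal threefolds over a computable field of characteristic zero with a splitting algorithm. His algorithm contains several unbounded searches, and the proofs that they stop do not say when. It is natural to ask how long the program takes, and how large its output can be, in terms of the input. In this paper we bound both in every dimension.

Let \((X,\Delta)\) be a projective klt pair of dimension \(n\ge2\), let \(a\) be a positive integer such that \(a(K_X+\Delta)\) is Cartier, and let \(H\) be an ample Cartier divisor. We use the program with scaling of \(H\) in the form of \cite{Kol21}:
\[
X=X_0\to Z_1\leftarrow X_1\to Z_2\leftarrow X_2\to\cdots.
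\]
As in \cite{Yas}, each \(X_{i-1}\to Z_i\) contracts a negative extremal face, and \(X_i\to Z_i\) is the relative canonical model. The steps occur at nef thresholds \(\lambda_1>\lambda_2>\cdots>0\). We measure \((X,\Delta,H)\) by its \emph{size}, a bound for degrees on a log resolution (Definition \ref{defn:size}). If \(X\) is smooth, \(\Delta=0\) and \(H\) is very ample, then \(a=1\) and the size is at most \(\max\{2,H^n\}\).

\begin{thm}\label{thm:main}
Let \(k\) be a computable field of characteristic zero. There is an algorithm, Algorithm \ref{algo:MMP}, that runs the minimal model program with scaling over \(k\) in every dimension. Its input is a klt pair \((X,\Delta)\) with \(X\subset\PP^N_k\), together with integers \(a\) and \(d\). Here \(a(K_X+\Delta)\) is Cartier, the size with respect to the hyperplane class \(H\) is at most \(d\), and \(X\) and \(a\Delta\) are given by linearly independent equations of degree at most \(d\). The algorithm returns all the \(\lambda_i\), \(X_i\) and \(Z_i\), ending with a minimal model or a Fano fibration. There is a constant \(c=c(N,a)\) such that the number of operations in \(k\) is at most
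\begin{enumerate}
\item \(d^c\), if \(K_X+\Delta\) is big;
\item \((dR/\lambda)^c\), where \(\lambda=\min\{1,\lambda_1,\lambda_2,\dots\}\), and \(R\) is the Cartier index of the transform of \(a(K_X+\Delta)\) on the minimal model, or \(R=1\) in the case of a fibration;
\item \(2^{2^{d^c}}\) in all cases.
\end{enumerate}
\end{thm}

Each variety in the output is the \(\Proj\) of an explicitly presented graded ring. Its generators are sections on \(X\), and so they also specify the maps. The algorithm consists of linear algebra and never factors a polynomial, so no splitting algorithm is needed. The integers \(a\) and \(d\) can themselves be computed (Remark \ref{rem:input}). The time bounds come from the following geometric statement.

\begin{thm}\label{thm:thresholds}
There is a constant \(c=c(n,a)\) with the following property. If \((X,\Delta,H)\) has size at most \(d\), then the program with scaling of \(H\) has at most \(2^{2^{d^c}}\) steps, and every threshold satisfies
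\[
\lambda_i\ge 2^{-2^{d^c}}.
\]
If it ends with a minimal model, the log canonical divisor of that model has Cartier index at most \(d^c\) at every point. If \(K_X+\Delta\) is big, there are at most \(d^c\) steps and \(\lambda_i\ge d^{-c}\).
\end{thm}

\begin{cor}\label{cor:uniruled}
A smooth uniruled complex projective variety of dimension \(n\) and degree \(d\ge2\) is covered by rational curves of degree at most \(2^{2^{d^c}}\), where \(c=c(n)\).
\end{cor}

The proof of Theorem \ref{thm:thresholds} has two parts. First, consecutive thresholds cannot be too far apart: \(1/\lambda_{i+1}\) is bounded by a polynomial in \(d\), in \(1/\lambda_i\) and in the Cartier index of \(K_{X_i}+\Delta_i\) (Proposition \ref{prop:gap}). It is important that the Cartier index of the transform of \(H\), which may be far larger, does not appear. For this we prove in Section \ref{sec:centres} versions of the base point free and rationality theorems that are polynomial in the \emph{local} indices of a Weil divisor. Second, among \(d^c\) disjoint ranges of the scaling parameter, one contains no threshold and carries a model of controlled index. This rests on a sublinear estimate for the number of values that valuations of bounded log discrepancy take on a divisor (Lemma \ref{lem:values}).

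One would like a polynomial bound in all cases. We prove it only when \(K_X+\Delta\) is big; Remark \ref{rem:open} explains where the general argument loses.

\subsection*{Comparison with earlier work}

An algorithmic approach to the program was proposed by Lazi\'c \cite{Lazic}. Hashizume \cite[Corollary 1.8]{Has} extended Yasuda's algorithm to every dimension when \(K_X\) or \(-K_X\) is big. Termination with scaling has recently been proved in every dimension; see Hacon and Wang \cite[Theorem 1.1]{HW}, who build on preprints of OpenAI. Abundance is announced in \cite{OAI}. Combined with the subroutines of \cite{Yas}, these results yield an algorithm in every dimension, but no estimate for it. We do not use abundance.

Han, Liu and Zhuang \cite{HLZ} gave explicit bounds for the number of steps of arbitrary programs on threefolds, and on fourfolds under a bigness assumption. Cascini and Zhang \cite{CZ} bounded the generators of some adjoint rings in dimension at most three. We know of no earlier bound for the running time of the program, even for threefolds.

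Lemma \ref{lem:index} is the argument of Han, Qi and Zhuang \cite{HQZ}. Section \ref{sec:values} follows the strategy of \cite{HW}: multiplier ideals stabilize, and a large Cartier index forces too many log discrepancies modulo \(\ZZ\). The countability argument used there is replaced by Lemma \ref{lem:values}. We quote one local statement from that preprint, Theorem \ref{thm:local}, and it is the only result from the 2026 preprints on which we rely. It is not used for the correctness of the output, for the case of big \(K_X+\Delta\), or for the estimate (2) of Theorem \ref{thm:main} whenever the program is finite. The exponents in (1) and (3) involve constants that we cannot compute, but the algorithm does not use them.

\subsection*{Convention}

We use the terminology of \cite{KM}. Varieties are geometrically integral. Our constructions commute with extension of the base field, so in Sections \ref{sec:scaling} to \ref{sec:values} we work over \(\CC\). A Weil divisor has integer coefficients. It has \emph{local indices at most \(r\)} if at each point its \(e\)-th multiple is Cartier for some \(1\le e\le r\). A section of a divisorial sheaf \emph{vanishes} at the points of the support of its divisor. Unless stated otherwise, a \emph{valuation} is a positive integer multiple of \(\ord_E\) for a prime divisor \(E\) over the variety. We write \(|G|_\QQ\) for the set of effective \(\QQ\)-divisors that are \(\QQ\)-linearly equivalent to \(G\).

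\section{The program with scaling and local indices}\label{sec:scaling}

\subsection{The program}

Put \(K:=K_X+\Delta\) and \(D:=aK\). A subscript \(i\) denotes the birational transform on \(X_i\). We start with \(X_0=X\) and \(\lambda_0=\infty\). Suppose that \((X_i,\Delta_i)\) is klt, that \(H_i\) is \(\QQ\)-Cartier, and that \(K_i+tH_i\) is ample for \(t<\lambda_i\) close to \(\lambda_i\). Let \(\lambda_{i+1}\) be the least \(t\ge0\) such that \(K_i+tH_i\) is nef. Then \(K_i+tH_i\) is ample for \(\lambda_{i+1}<t<\lambda_i\).

If \(\lambda_{i+1}=0\), the program ends with the minimal model \(X_i\). Otherwise we call \(\lambda_{i+1}\) a \emph{threshold}. It is rational, and \(K_i+\lambda_{i+1}H_i\) is \(\QQ\)-linearly equivalent to the pullback of an ample \(\QQ\)-divisor by a contraction \(X_i\to Z_{i+1}\), for which \(-K_i\) is relatively ample. If \(\dim Z_{i+1}<n\), the program ends with this Fano fibration. If not, the relative canonical model \(X_{i+1}\to Z_{i+1}\) exists by \cite[Theorem 1.2]{BCHM}, it is small, and \(X_{i+1}\) satisfies the same assumptions; see \cite{Kol21} and \cite[Section 6]{Yas}.

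Let \(A_i(v)\) be the log discrepancy of a valuation \(v\) with respect to \((X_i,\Delta_i)\). The negativity lemma gives \(A_j\ge A_{j-1}\), and the \(j\)-th step is crepant for \(K+\lambda_jH\). Hence for every rational \(t\) and every \(G\sim_\QQ K+tH\) we have
\begin{equation}\label{eq:ell}
v(G)-v(G_i)=\ell_i(v,t):=\sum_{j=1}^{i}\Bigl(1-\frac{t}{\lambda_j}\Bigr)\bigl(A_j(v)-A_{j-1}(v)\bigr).
\end{equation}
For integers \(q>0\) and \(p\ge0\), we call \(p/(aq)\) the \emph{slope} of \(qD+pH\). If the slope is at most \(\lambda_i\), then \eqref{eq:ell} gives
\begin{equation}\label{eq:sections}
H^0(X,qD+pH)=H^0(X_i,qD_i+pH_i).
\end{equation}
Put \(\sigma_v(t):=\inf\{v(G)\mid G\in|K+tH|_\QQ\}\). For rational \(t>0\), formula \eqref{eq:ell} also gives
\begin{equation}\label{eq:sigma}
\sigma_v(t)\ge\ell_i(v,t),\quad\text{with equality if }\lambda_{i+1}\le t\le\lambda_i,
\end{equation}
because \(K_i+tH_i\) is semi-ample in that range.

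\subsection{Size and local indices}

\begin{defn}\label{defn:size}
Let \(d\ge2\) be an integer. We say that \((X,\Delta,H)\) has \emph{size at most \(d\)} if there are a log resolution \(\mu\colon W\to X\) of \((X,\Delta)\) and a very ample divisor \(H_W\) on \(W\) such that
\[
H_W^n\le d,\qquad \mu^*H\cdot H_W^{n-1}\le d,\qquad E_W\cdot H_W^{n-1}\le d.
\]
Here \(E_W\) is the reduced sum of the exceptional divisors and of the components of \(\mu^{-1}_*\Delta\).
\end{defn}

We fix such data. Put \(\deg G:=\mu^*G\cdot H_W^{n-1}\), and let \(A_W\) be the log discrepancy with respect to \((W,0)\). The genus bound for a general curve section gives \(K_W\cdot H_W^{n-1}\le d^2\). Since \(\mu^*K-K_W\le(1-1/a)E_W\), we get \(\deg K\le2d^2\). The same inequality and \(v(E_W)\le A_W(v)\) give the first of the estimates
\begin{equation}\label{eq:izumi}
A_W(v)\le aA_0(v),\qquad v(G)\le(\deg G)A_W(v)\quad(G\ge0).
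\end{equation}
The second holds because \(\mu^*G\) has multiplicity at most \(\deg G\) at every point \cite[Proposition 9.5.13]{Laz}.

\begin{lem}[{cf.~\cite{HQZ}}]\label{lem:index}
Suppose that \(v(G_i)\le TA_i(v)\) for all \(G\in|H|_\QQ\) and all \(v\). Then every \(\QQ\)-Cartier Weil divisor on \(X_i\) has local indices at most \((nT)^n\). The assumption holds for \(T=\max\{ad,1/\lambda_i\}\).
\end{lem}

\begin{proof}
The pairs \((X_i,\Delta_i+G_i/T)\) are log canonical, so the assumed inequality holds also for every real valuation \(v\) of finite log discrepancy centred at a closed point \(y\). For divisible \(m\), the space \(H^0(X,mH)\) therefore injects into the quotient of \(\cO_{X_i,y}\) by the ideal \(\{h\mid v(h)>mTA_i(v)\}\). Letting \(m\) grow, we get \(1\le H^n\le T^nA_i(v)^n\vol(v)\). Thus the normalized volume of \((X_i,\Delta_i)\) at \(y\) is at least \(T^{-n}\). By \cite[Corollary 1.4]{XZ}, the index at \(y\) of a \(\QQ\)-Cartier Weil divisor is at most \(n^n\) divided by this volume.

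For the last assertion, \eqref{eq:ell} gives \(v(G_i)-v(G)\le(A_i(v)-A_0(v))/\lambda_i\), and \eqref{eq:izumi} gives \(v(G)\le adA_0(v)\).
\end{proof}

\section{Centres and base point freeness for Weil divisors}\label{sec:centres}

In this section, we run the method of Kawamata and Shokurov, as in the effective theorem of Koll\'ar \cite{Kol93}, for divisors that need not be Cartier. We fix a projective klt pair \((Y,\Delta_Y)\) of dimension \(n\). For a positive integer \(r\), put
\[
\nu=\nu(r):=(n+1)r^{2n+1}.
\]

\subsection{Centres}

Let \(S\) be a smooth projective variety, and let \(B\) and \(M\) be \(\QQ\)-divisors on it, not necessarily effective. Define
\[
\Gamma(S,B;M):=\{0\}\cup\{h\in\CC(S)^\times\mid (S,B-M-\Div h)\text{ is sub-klt}\}.
\]
This space does not change when we pass to a higher smooth model with the crepant pullback of \(B\). If \(\Supp B\cup\Supp M\) has simple normal crossings (snc), it equals \(H^0(S,\lceil M-B\rceil)\). If moreover \(M-(K_S+B)\) is nef and big, the higher cohomology of \(\lceil M-B\rceil\) vanishes by the Kawamata--Viehweg theorem.

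\begin{lem}\label{lem:recurrence}
Suppose that \(\dim S\le n\), that the coefficients of \(M\) have denominators at most \(r\), and that \(P\) is an integral divisor. If \(\chi(S,\lceil jM+P-B\rceil)\) vanishes for \(\nu/r\) consecutive integers \(j\), then it vanishes for all \(j\in\ZZ\).
\end{lem}

\begin{proof}
Write \(\lceil jM+P-B\rceil=jM+P-B+\sum_Ec_E(j)E\). Each \(c_E\) is periodic with period at most \(r\). By the Riemann--Roch theorem, \(\chi\) is a polynomial of degree at most \(n\) in \(j\) and the \(c_E(j)\). Each monomial is a power of \(j\) times a function of period at most \(r^n\). So \(\chi\) is annihilated by \(\prod_{e=1}^{r^n}(\tau^e-1)^{n+1}\), where \(\tau\) is the shift \(j\mapsto j+1\). This operator is monic in \(\tau\), has constant term \(\pm1\), and has degree at most \(\nu/r\).
\end{proof}

\begin{defn}\label{defn:centre}
Let \(\pi\colon S\to Y\) be a morphism from a smooth projective variety of dimension at most \(n\), and let \(B\) be a \(\QQ\)-divisor on \(S\) with snc support. A \(\QQ\)-Cartier \(\QQ\)-divisor \(\omega\) on \(Y\) is a \emph{bound} for \((S,B)\) if the following hold.
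\begin{enumerate}
\item[(a)] \(\pi^*\omega-(K_S+B)\) is nef and big.
\item[(b)] Let \(M\) be a \(\QQ\)-Cartier Weil divisor on \(Y\) such that \(M-\omega\) is nef and \(\pi(S)\not\subset\Supp M\). For every nonzero \(h\in\Gamma(S,B;\pi^*M)\) there is \(G\in|M|\) with \(\pi(S)\not\subset\Supp G\) and \(\pi^*G=\pi^*M+\Div h\).
\end{enumerate}
We call \((S,B)\) a \emph{centre} if it has a bound. Given a morphism \(f\colon Y\to Z\) and a scheme point \(z\in Z\), we say that it is \emph{klt over \(z\)} if \(z\in f\pi(S)\) and no component of \(B\) with coefficient at least one has \(z\) in its image.
\end{defn}

Both conditions persist when we add a nef divisor to \(\omega\) or pass to a higher model, and (b) persists when we increase \(B\). If \(\pi\) is a log resolution and \(K_S+B=\pi^*(K_Y+\Delta_Y)\), then (b) holds for every \(\omega\): the sub-klt condition at the prime divisors of \(Y\) forces \(M+\Div h\ge0\). We call this the \emph{initial centre}.

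For any centre and any \(\QQ\)-Cartier Weil divisor \(M\) with \(\pi(S)\not\subset\Supp M\), we have
\begin{equation}\label{eq:saturation}
0\ne h\in\Gamma(S,B;\pi^*M)\ \Longrightarrow\ \pi^*M+\Div h\ge0.
\end{equation}
To see this, apply (b) after adding to \(M\) a sufficiently ample effective Cartier divisor that misses a given point of \(\pi(S)\).

\begin{lem}\label{lem:cut}
Let \((S,B)\) be a centre, klt over \(z\), such that \(\pi^*\theta-(K_S+B)\) is nef and big. Let \(G\equiv\pi^*\xi\) be an effective \(\QQ\)-divisor on \(S\) with \(z\in f\pi(\Supp G)\). Here \(\theta\) and \(\xi\) are \(\QQ\)-Cartier \(\QQ\)-divisors on \(Y\). After passing to a higher model, there are a rational number \(u>0\), a \(\QQ\)-divisor \(B'\ge B+uG\) with snc support, and a component \(T\) of \(G\), with the following properties.
\begin{enumerate}
\item \(\pi^*(\theta+u\xi)-(K_S+B')\) is ample.
\item \(T\) has coefficient one in \(B'\), and \(z\in f\pi(T)\). No other component of \(B'\) with coefficient at least one has \(z\) in its image.
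\item With \(B_T:=(B'-T)|_T\), the pair \((T,B_T)\) is a centre, klt over \(z\).
\item If \(\omega\) is a bound for \((S,B)\) and \(\omega-\theta-u\xi\) is nef, then \(\omega\) is a bound for \((S,B')\) and for \((T,B_T)\). Moreover, for \(M\) as in condition \textup{(b)} for \(T\), every element of \(\Gamma(T,B_T;\pi^*M|_T)\) extends to an element of \(\Gamma(S,B;\pi^*M)\).
\end{enumerate}
\end{lem}

\begin{proof}
By Kodaira's lemma, on a higher model there is an effective \(F\) with arbitrarily small coefficients such that \(\pi^*\theta-(K_S+B)-F\) is ample and all the supports together are snc. We take \(F\) so small that \(B+F\) is still klt over \(z\). Let \(u\) be the least number for which some component \(T\) of \(B+F+uG\) with \(z\in f\pi(T)\) has coefficient one. After adding a small multiple of \(T\) to \(F\) and redefining \(u\), the component \(T\) is unique. Then \(B':=B+F+uG\) satisfies (1) and (2).

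For (4), we pass to a model on which \(\pi^*M\) is also snc with the other divisors. Since \(H^1(S,\lceil\pi^*M-B'\rceil)=0\), the restriction map
\[
H^0(S,\lceil\pi^*M-B'\rceil+T)\to H^0(T,\lceil\pi^*M|_T-B_T\rceil)
\]
is surjective. Its source lies in \(\Gamma(S,B;\pi^*M)\), because \(B'\ge B\), and \(T\) has coefficient less than one in \(B\) and zero in \(\pi^*M\). So (b) for \(S\) implies (b) for \(T\). Condition (a) follows from (1) and adjunction. Taking \(\omega\) sufficiently ample gives (3).
\end{proof}

\subsection{Two effective statements}

\begin{prop}\label{prop:free}
Let \(f\colon Y\to Z\) be a contraction, possibly the identity. Let \(L\) be a Weil divisor with local indices at most \(r\) that is \(\QQ\)-linearly equivalent to the pullback of an ample \(\QQ\)-divisor on \(Z\). Let \((S,B)\) be a centre, klt over \(z\in Z\), with bound \(xL\) for a positive integer \(x\). Then there are an integer \(b\) with \(x\le b\le(3\nu)^{\dim S+1}x\) and \(G\in|bL|\) such that \(z\notin f(\Supp G)\) and \((S,B-\pi^*G)\) is sub-klt.
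\end{prop}

\begin{proof}
We use induction on \(\dim S\). Choose \(e\le r\) and \(L'\sim eL\) with \(\pi(S)\not\subset\Supp L'\), and pass to a model on which all supports are snc. For \(j\ge x\) we have
\[
\dim\Gamma(S,B;j\pi^*L')=\chi(S,\lceil j\pi^*L'-B\rceil).
\]
This is positive for large and divisible \(j\), since \((f\pi)_*\cO_S(\lceil-B\rceil)\) has the section \(1\) near \(z\). By Lemma \ref{lem:recurrence}, it is positive for some \(j\) with \(x\le j<x+\nu/r\). Put \(b=je\). Condition (b) gives \(G\in|bL|\) such that \(\pi(S)\not\subset\Supp G\) and \((S,B-\pi^*G)\) is sub-klt. The support of \(G\) is a union of fibres of \(f\). So we are done unless \(z\in f\pi(\Supp\pi^*G)\), which is impossible if \(\dim S=0\).

In the remaining case, \((S,B+\pi^*G)\) is not sub-klt over any neighbourhood of \(z\). Indeed, otherwise \(1\in\Gamma(S,B;\pi^*(f^*A-G))\) for some effective Cartier divisor \(A\) on \(Z\) missing \(z\), against \eqref{eq:saturation}. Hence Lemma \ref{lem:cut}, applied to \(\pi^*G\) with \(\theta=xL\) and \(\xi=bL\), has \(u\le1\). It produces a centre \(T\) with bound \((x+b)L\), and \(x+b\le3\nu x\).

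By induction there are \(b'\) with \(x+b\le b'\le(3\nu)^{\dim S+1}x\) and \(G'\in|b'L|\) such that \(z\notin f(\Supp G')\) and \(1\in\Gamma(T,B_T;\pi^*G'|_T)\). Extend \(1\) to \(S\) by Lemma \ref{lem:cut}(4), and then apply (b). We get \(G''\in|b'L|\) such that \((S,B-\pi^*G'')\) is sub-klt and \(\pi^*G''|_T=\pi^*G'|_T\). As \(z\in f\pi(T)\), it follows that \(z\notin f(\Supp G'')\).
\end{proof}

\begin{prop}\label{prop:length}
Let \(f\colon Y\to Z\) be a contraction that contracts a curve \(C\), and let \(\eta\in Y\) be the generic point of \(C\). Let \(P\) be \(\QQ\)-linearly equivalent to the pullback of an ample \(\QQ\)-divisor on \(Z\). Let \(M\) be a Weil divisor with local indices at most \(r\) such that \(-M\) is \(f\)-ample. Suppose that \((S,B)\) is a centre, klt over \(\eta\), and that
\[
\pi^*(xM+yP)-(K_S+B)
\]
is nef and big for some \(x,y\in\QQ\). Then \(x\le\nu\).
\end{prop}

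\begin{proof}
Take a counterexample with \(\dim S\) minimal. We may assume that \(P\) is Cartier and that \(\pi(S)\not\subset\Supp P\). Choose \(e\le r\) and \(M'\sim eM\) with \(\pi(S)\not\subset\Supp M'\). On a model where all supports are snc, put
\[
\chi(j,m):=\chi(S,\lceil\pi^*(jM'+mP)-B\rceil).
\]
If \(je<x\) and \(m\) is large, then \(jM'+mP-(xM+yP)\) is ample, so that
\[
\chi(j,m)=\dim\Gamma(S,B;\pi^*(jM'+mP)).
\]
Since \(\pi_*\cO_S(\lceil-B\rceil)\ne0\), we have \(\chi(j,m)>0\) when \(j<0\) and \(jM'+mP\) is a high multiple of an ample Cartier divisor. For fixed \(j\), the function \(\chi(j,m)\) is a polynomial in \(m\). By Lemma \ref{lem:recurrence}, this polynomial is nonzero for some \(1\le j\le\nu/r\). For this \(j\) we have \(je\le\nu<x\).

By \eqref{eq:saturation}, there is then an effective \(G\equiv\pi^*(jeM+mP)\). It is negative on every curve of \(S\) that maps onto \(C\), so \(\eta\in\pi(\Supp G)\). Lemma \ref{lem:cut} gives a centre of smaller dimension that satisfies the hypothesis with \(x+uje\) in place of \(x\). This contradicts minimality.
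\end{proof}

\section{Nef thresholds}\label{sec:thresholds}

We return to the notation of Section \ref{sec:scaling}.

\subsection{Numerators and discrepancies}

\begin{prop}\label{prop:numerator}
Let \(0<\eps\le1\) and \(r:=(n\max\{ad,1/\eps\})^n\), rounded up to an integer. Every threshold \(\lambda_i\ge\eps\) belongs to the set
\[
\cT_\eps:=\{p/(aq)\ge\eps\mid p,q\in\ZZ_{>0},\ p\le a\nu(r)\}.
\]
In particular, there are at most \(a\nu(r)^2/\eps\) such thresholds.
\end{prop}

\begin{proof}
Write \(a\lambda_i=p/q\) in lowest terms, and choose integers with \(q'p-p'q=1\). On \(Y=X_{i-1}\) put \(P=qD_{i-1}+pH_{i-1}\) and \(M=q'D_{i-1}+p'H_{i-1}\). Then \(aK_{i-1}=pM-p'P\), so \(-M\) is ample over \(Z_i\). By Lemma \ref{lem:index}, \(M\) has local indices at most \(r\). The initial centre satisfies the hypothesis of Proposition \ref{prop:length} for every \(x<p/a\) and large \(y\). Hence \(p/a\le\nu(r)\).
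\end{proof}

\begin{prop}\label{prop:jump}
If the \(i\)-th step is birational and \(D_{i-1}\) has local indices at most \(r\), then there is a valuation \(v\) with
\[
A_i(v)-A_{i-1}(v)\ge\frac{A_{i-1}(v)}{2a\nu(r)}.
\]
\end{prop}

\begin{proof}
Let \(\pi\colon S\to X_{i-1}\) and \(\pi'\colon S\to X_i\) be a common log resolution, and let \((S,B)\) be the initial centre for \(X_{i-1}\). Put \(E:=\pi^*K_{i-1}-\pi'^*K_i\ge0\) and \(x:=2a\nu(r)\). If there is no such \(v\), then \((S,B+xE)\) is sub-klt. With \(P=K_{i-1}+\lambda_iH_{i-1}\), the divisor
\[
\pi^*(xK_{i-1}+yP)-(K_S+B+xE)=-\pi^*K_{i-1}+x\pi'^*K_i+y\pi^*P
\]
is nef and big for large \(y\). So \((S,B+xE)\) is a centre. Proposition \ref{prop:length} with \(M=D_{i-1}\) gives \(x/a\le\nu(r)\), a contradiction.
\end{proof}

We will use two standard inequalities for nef \(\QQ\)-divisors \(Q\) and \(L\) on a projective variety of dimension \(w\). By Siu's criterion \cite[Theorem 2.2.15]{Laz}, \(Q-L\) is big if \(Q^w>wQ^{w-1}\cdot L\). By the Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{Laz}, \(Q^w\le(Q\cdot L^{w-1})^w\) if \(L^w\ge1\).

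\begin{prop}\label{prop:big}
If \(K\) is big, then every threshold is at least \(d^{-c}\), where \(c=c(n,a)\).
\end{prop}

\begin{proof}
By \cite{BCHM}, the pullback of \(K\) to some model over \(W\) is the sum of an effective divisor and a nef \(\QQ\)-divisor \(Q\) with \(Q^n=\vol(K)\). By \cite[Theorem 1.3]{HMX}, \(\vol(K)\ge v_0\) for a rational number \(0<v_0\le1\) depending only on \(n\) and \(a\). We also have \(Q^{n-1}\cdot H\le(Q+H)^n\le(3d^2)^n\). So Siu's criterion gives \(G\in|K-\beta H|_\QQ\) with \(\beta:=v_0/(2n(3d^2)^n)\).

For \(G'\in|H|_\QQ\), apply \eqref{eq:ell} with \(t=0\) and \eqref{eq:izumi} to \(G+\beta G'\). For every \(i\) we get
\[
v(G_i)+\beta v(G'_i)\le2ad^2A_i(v).
\]
Thus Lemma \ref{lem:index} bounds the local indices on every \(X_i\) by \(r:=\lceil(2nad^2/\beta)^n\rceil\). Moreover \((X_i,\Delta_i+\alpha G_i)\) is klt for \(\alpha:=1/(4ad^2)\). If \(\lambda:=\lambda_{i+1}>0\) and \(P:=K_i+\lambda H_i\), then
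\[
K_i+\alpha G_i\sim_\QQ\Bigl(1+\alpha+\frac{\alpha\beta}{\lambda}\Bigr)K_i-\frac{\alpha\beta}{\lambda}P.
\]
Proposition \ref{prop:length}, applied to the initial centre of this pair and to \(M=D_i\), gives \(\alpha\beta/(a\lambda)\le\nu(r)\).
\end{proof}

\subsection{The gap between consecutive thresholds}

Put \(\bar\lambda_i:=\min\{1,\lambda_i\}\).

\begin{prop}\label{prop:gap}
There is a positive integer \(c_0\), computable from \(n\) and \(a\), with the following property. If \(RD_i\) is Cartier for a positive integer \(R\), then either \(\lambda_{i+1}=0\) or
\[
\lambda_{i+1}>\Bigl(\frac{\bar\lambda_i}{dR}\Bigr)^{c_0}.
\]
\end{prop}

\begin{proof}
We work on \(Y=X_i\) and drop the subscript from \(K_i\), \(D_i\) and \(H_i\). Put \(m:=\lceil2/\bar\lambda_i\rceil\) and \(L:=mD+H\). We may assume that \(0<\lambda_{i+1}\le1/(2am)\). Looking at slopes, we see that \(L\) is ample and \(2L-D\) is nef. Put
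\[
\delta:=\frac{a\lambda_{i+1}}{1-am\lambda_{i+1}}\le2a\lambda_{i+1}\le1,\qquad Q:=D+\delta L,\qquad\xi:=D+(2n-1)Q.
\]
Then \(Q\) is a positive multiple of \(K+\lambda_{i+1}H\). The divisors \(Q\), \(3L-Q\) and \(6nL-\xi\) are nef, and \(Q-K\) is ample.

Let \(r\) be the bound for local indices given by Lemma \ref{lem:index}, rounded up, and put
\[
\nu:=\nu(r),\qquad x_1:=3+6n\nu,\qquad b_1:=(3\nu)^{n+1}x_1,\qquad\kappa:=rb_1.
\]
On a common resolution of \(W\) and \(Y\), formula \eqref{eq:ell} gives \(L\cdot H_W^{n-1}\le2amd^2+d\). Hence \(L^n\le(2amd^2+d)^n\). So \(\kappa\) and \(L^n\) are bounded by computable powers of \(d/\bar\lambda_i\), and it suffices to derive a contradiction from
\begin{equation}\label{eq:tiny}
4^n\kappa^{2n}(L^n)\,\delta<R^{-n}.
\end{equation}

We will use the following observation. Let \(V\subset Y\) be a subvariety, and let \(G\in|bL|\) with \(b\le b_1\) and \(V\not\subset\Supp G\). Since \(G\) has local indices at most \(r\), we have
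\begin{equation}\label{eq:cycle}
L\cdot V\equiv\sum m_\alpha V_\alpha,\qquad m_\alpha\ge1/\kappa,
\end{equation}
where \(V_\alpha\) runs over the components of \(V\cap\Supp G\).

\textbf{Step 1:} We show that \(\xi|_V\) is big for every subvariety \(V\) of dimension \(w>0\) with \(L^w\cdot V\le\kappa^nL^n\).

By Proposition \ref{prop:free} for the initial centre, the members of \(|bL|\) with \(1\le b\le b_1\) have no common point. Fix \(0\le j\le w\). Applying \eqref{eq:cycle} repeatedly, we write \(L^{w-j}\cdot V\) as a combination of \(j\)-dimensional subvarieties \(V'\) with coefficients at least \(\kappa^{-n}\). Each of them has \(L^j\cdot V'\le\kappa^{2n}L^n\). Since \(Q\) and \(3L-Q\) are nef, \eqref{eq:tiny} gives
\[
D^j\cdot V'=(Q-\delta L)^j\cdot V'\ge-4^j\delta\,(L^j\cdot V')>-R^{-n}.
\]
The left side lies in \(R^{-j}\ZZ\), so it is nonnegative. Therefore \(D^j\cdot L^{w-j}\cdot V\ge0\).

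It follows that the polynomial \(\Phi(u):=(D+uL)^w\cdot V\) has degree \(w\) and nonnegative coefficients. Hence \(\Phi(\delta)>0\) and \(\delta\Phi'(\delta)\le w\Phi(\delta)\). In other words,
\[
Q^w\cdot V>0\qquad\text{and}\qquad Q^w\cdot V\ge\delta\,Q^{w-1}\cdot L\cdot V.
\]
By Siu's criterion, \(Q-\frac{\delta}{2n}L=\frac{1}{2n}\xi\) is big on \(V\).

\textbf{Step 2:} Let \(\eta\) be the generic point of a curve contracted by \(Y\to Z_{i+1}\). Consider centres \((S,B)\), klt over \(\eta\) and with bound \(x_1L\), that satisfy the following two conditions, where \(V:=\pi(S)\) and \(w:=\dim V\):
\begin{itemize}
\item \(\pi^*(Q+u\xi)-(K_S+B)\) is nef and big for some rational \(u\ge0\);
\item \(L^w\cdot V\le\kappa^{n-w}L^n\).
\end{itemize}
The initial centre is one of them. We will construct from any such centre another of smaller dimension, which is absurd.

By Step 1, \(\xi|_V\) is \(\QQ\)-linearly equivalent to an effective \(\QQ\)-Cartier divisor on \(V\). Its support contains \(\eta\), since \(\xi\) is negative on the curve. Apply Lemma \ref{lem:cut} to its pullback to \(S\). We obtain \(B'\) and a centre \((T,B_T)\) that satisfies the first condition with some \(u'>u\). As
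\[
Q+u'\xi=u'D+(1+(2n-1)u')Q,
\]
Proposition \ref{prop:length} gives \(u'\le\nu\). Hence \(x_1L-Q-u'\xi\) is nef. By Lemma \ref{lem:cut}(4), \(x_1L\) is a bound for both \((S,B')\) and \((T,B_T)\).

It remains to bound the degree of \(V_T:=\pi(T)\). Let \(U\subset Y\) be the complement of the images of the components of \(B'\), other than \(T\), that have coefficient at least one. Then \(\eta\in U\). For a closed point \(y\in(V\setminus V_T)\cap U\), the centre \((S,B')\) is klt over \(y\). Proposition \ref{prop:free} gives \(G_y\in|bL|\), with \(b\le b_1\), such that \(y\notin\Supp G_y\) and \((S,B'-\pi^*G_y)\) is sub-klt. Since \(T\) has coefficient one in \(B'\), we have \(V_T\subset\Supp G_y\).

Every subvariety \(V'\) with \(V_T\subsetneq V'\subset V\) contains such a point \(y\). By \eqref{eq:cycle}, some component of \(V'\cap\Supp G_y\) contains \(V_T\) and has \(L\)-degree at most \(\kappa\) times that of \(V'\). Starting from \(V\) and repeating until we reach \(V_T\), we get the second condition for \(T\).
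\end{proof}

\section{Values of valuations and Cartier indices}\label{sec:values}

In this section, we prove Theorem \ref{thm:thresholds}. The letter \(c\) denotes a constant depending only on \(n\) and \(a\), which may change from line to line.

\subsection{A large index gives many log discrepancies}

The following statement is \cite[Theorem 4.1]{HW}, where it is quoted from a preprint of OpenAI. The divisorial valuations in it need not be integer-valued.

\begin{thm}\label{thm:local}
Let \((V_i,o_i)\) be a sequence of algebraic Gorenstein klt germs of a fixed dimension \(n\ge2\). Suppose that a finite cyclic group \(G_i\) acts on an affine representative of \(V_i\), fixes \(o_i\), and admits a semi-invariant generator of the canonical sheaf. Let \(\gamma_i\in G_i\). After passing to a subsequence, there are a constant \(C\), a positive integer \(l\), and divisorial valuations \(w_i\) centred at \(o_i\), such that \(A_{V_i}(w_i)\le C\) and
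\[
\exp(2\pi\sqrt{-1}\,w_i(h))=\chi(\gamma_i)^l
\]
for every nonzero semi-invariant rational function \(h\) with character \(\chi\).
\end{thm}

\begin{lem}\label{lem:local}
There is a positive integer \(C=C(n)\) with the following property. Let \((Y,\Delta_Y)\) be a \(\QQ\)-factorial klt pair of dimension \(n\) with \(a\Delta_Y\) integral. Suppose that \(D_Y:=a(K_Y+\Delta_Y)\) has Cartier index \(\rho\) at a closed point \(y\). Then for every \(j\in\ZZ\) there are a valuation \(v\) and an integer \(1\le l\le C\) such that
\[
A_{Y,\Delta_Y}(v)\le C\qquad\text{and}\qquad aA_{Y,\Delta_Y}(v)\equiv lj/\rho\pmod\ZZ.
\]
\end{lem}

\begin{proof}
There is \(C=C(n)\) such that the conclusion of Theorem \ref{thm:local} holds for every single germ and group element, with log discrepancy at most \(C\) and some \(l\le C\). Otherwise, choosing a counterexample for each of \(C=1,2,\dots\) gives a sequence that contradicts the theorem.

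Let \((V,o)\to(Y,y)\) be the quasi-\'etale abelian cover associated with the finite subgroup of the local class group generated by \(K_Y\) and \(D_Y\). It is Gorenstein and klt, and its Galois group fixes \(o\). So the canonical sheaf has a semi-invariant generator. Likewise the pullback of \(D_Y\) has a semi-invariant local equation \(h\), whose character \(\chi\) has order \(\rho\). Choose \(\gamma\) with \(\chi(\gamma)=\exp(-2\pi\sqrt{-1}j/\rho)\), and take \(w\) and \(l\) for the group generated by \(\gamma\).

The restriction \(v\) of \(w\) to \(\CC(Y)\) is divisorial. It is integer-valued, since invariant functions have trivial character. We have \(A_{Y,\Delta_Y}(v)\le A_V(w)\le C\) and \(v(D_Y)=w(h)\equiv-lj/\rho\). Finally, \(aA_{Y,\Delta_Y}(v)+v(D_Y)\) is an integer by the definition of log discrepancy.
\end{proof}

\subsection{A divisor has few values}

On a divisor of degree \(e\), valuations of bounded log discrepancy take \(O(e)\) values, by \eqref{eq:izumi}. We need to save a power of \(e\).

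\begin{lem}\label{lem:values}
For positive integers \(n\) and \(C'\) there are \(c'>0\) and \(0<\vartheta\le1\) with the following property. Let \(W\) be a smooth projective variety of dimension \(n\) with a very ample divisor \(H_W\). Let \(F\) be an effective divisor with \(F\cdot H_W^{n-1}\le e\), where \(e\ge1\). Then
\[
\#\{v(F)\mid A_W(v)\le C'\}\le c'e^{1-\vartheta}.
\]
\end{lem}

\begin{proof}
\textbf{Step 1:} We reduce to a statement on jets in \(\Aff^n\). Put \(m:=2C'\). Let \(v=q\ord_E\) with \(A_W(v)\le C'\), where \(E\) lies on a smooth model \(W'\to W\). Take an arc \(\alpha'\) on \(W'\) with contact order \(q\) with \(E\) at a general point, and let \(\alpha\) be its image on \(W\). The Jacobian has order \(q'=A_W(v)-q\) along \(\alpha'\). By Hensel's lemma (see \cite[Lemma 3.4]{DL}), every arc congruent to \(\alpha\) modulo \(t^{m+1}\) lifts to an arc congruent to \(\alpha'\) modulo \(t^{m+1-q'}\). Since \(m+1-q'>q\), the divisor \(F\) has order exactly \(v(F)\) along every such arc.

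Given finitely many such valuations, choose a general linear projection \(\psi\colon W\to\PP^n\). It is \'etale at the closed point of each chosen arc \(\alpha\), and the other points of the fibre through that point are not on \(F\). So \(\psi^*\psi_*F=F\) near these points. Let \(g\) be an equation of \(\psi_*F\), of degree at most \(e\), on an affine chart containing their images. For an \(m\)-jet \(\gamma\in\Aff^{n(m+1)}\) and \(z\in\Aff^n\), write
\[
g(\gamma(t)+t^{m+1}z)=\sum_jg_j(\gamma,z)t^j,\qquad o(\gamma):=\min\{j\mid g_j(\gamma,\cdot)\ne0\}.
\]
Each of the numbers \(v(F)\) is a value of \(o\), so it suffices to count the values of \(o\).

\textbf{Step 2:} For all \(j\) and \(z\), the polynomial \(g_j(\cdot,z)\) has multiplicity at least \((o(\gamma)-j)/(m+1)\) at \(\gamma\). Indeed, differentiating in \(z\) shows that each partial derivative of \(g\) of order \(p\), evaluated at \(\gamma(t)+t^{m+1}z\), has order at least \(o(\gamma)-(m+1)p\) in \(t\). A derivative of \(\sum g_jt^j\) of order \(p\) in the coordinates of \(\gamma\) is one of these expressions times a nonnegative power of \(t\). So its coefficient of \(t^j\) vanishes when \(j<o(\gamma)-(m+1)p\).

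\textbf{Step 3:} We show by induction on \(w\) that \(o\) takes at most \(c_w\delta^{2^w}e^{1-\vartheta_w}\) values on an irreducible subvariety \(Z\subset\Aff^{n(m+1)}\) of dimension \(w\) and degree \(\delta\). Here
\[
\vartheta_0:=1,\qquad\vartheta_w:=\vartheta_{w-1}/(1+2^{w-1}),
\]
and \(c_w\) depends only on \(w\) and \(m\). The case \(w=0\) is clear, and the case \(Z=\Aff^{n(m+1)}\) proves the lemma.

Let \(j\) be the minimum of \(o\) on \(Z\), and choose \(z\) such that \(g_j(\cdot,z)\) is nonzero on \(Z\). Let \(p\colon Z\to\Aff^w\) be a general linear projection, and let \(\bar g\) be the norm of \(g_j(\cdot,z)\). It is a nonzero polynomial of degree at most \(\delta e\). Its multiplicity at \(p(\gamma)\) is at least that of \(g_j(\cdot,z)\) at \(\gamma\). Indeed, its order along a general line through \(p(\gamma)\) is the sum of the orders of \(g_j(\cdot,z)\) along the branches over \(p(\gamma)\) of the preimage of the line, and one branch passes through \(\gamma\).

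Put \(h:=\lceil e^{1-\vartheta_w}\rceil\) and \(\Sigma:=\{\gamma\in Z\mid o(\gamma)\ge j+h\}\). By Step 2, \(\bar g\) has multiplicity at least \(h/(m+1)\) along \(p(\Sigma)\). We now use the argument of Skoda and Esnault--Viehweg \cite[Section 10.1]{Laz}. The multiplier ideal on \(\PP^w\) of the hypersurface \(\bar g=0\), taken with coefficient \(w(m+1)/h\), vanishes along \(p(\Sigma)\). Its twist by \(\lfloor w(m+1)\delta e/h\rfloor\) is globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity. Hence \(p(\Sigma)\) lies in the zero set of a nonzero polynomial of degree at most \(w(m+1)\delta e^{\vartheta_w}\).

Thus \(\Sigma\) lies in a union of subvarieties of dimension \(w-1\) and total degree at most \(w(m+1)\delta^2e^{\vartheta_w}\). The number of values of \(o\) on \(Z\) is at most
\[
h+c_{w-1}\bigl(w(m+1)\delta^2e^{\vartheta_w}\bigr)^{2^{w-1}}e^{1-\vartheta_{w-1}},
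\]
which has the required form.
\end{proof}

\subsection{Ranges without thresholds}

Let \(s\) be a positive multiple of \(a\), and let \(t\in(0,1]\) be a rational number such that \(K+tH\) is big. Let \(\cJ_s(t)\subset\cO_W\) be the asymptotic multiplier ideal of \(s\mu^*(K+tH)\). It is the largest of the ideals \(\cJ(W,s\mu^*G)\) with \(G\in|K+tH|_\QQ\); see \cite[Section 11.1]{Laz}. It can only shrink as \(t\) decreases, and
\begin{equation}\label{eq:multiplier}
v(\cJ_s(t))\le s\sigma_v(t)\le v(\cJ_s(t))+A_W(v).
\end{equation}
The first inequality follows from subadditivity and the second from the definition. Put
\[
\cL_s:=\cO_W\bigl(K_W+s\mu^*(K+H)+(n+1)H_W\bigr),\qquad e_s:=(n+5)d^2s.
\]
The sheaf \(\cL_s\otimes\cJ_s(t)\) is globally generated \cite[Proposition 9.4.26]{Laz}. Members of \(|\cL_s|\) have degree at most \(e_s\), hence multiplicity at most \(e_s\) at any point. So \(h^0(\cL_s)\le(e_s+1)^n\). We write
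\[
\varphi_i(v):=A_i(v)-A_0(v)=\ell_i(v,0).
\]

\begin{lem}\label{lem:K-index}
There are positive integers \(s_1,r_1\le d^c\) with the following property. Suppose that, for some \(t\) as above,
\[
0\le\varphi_i(v)-\sigma_v(t)\le A_W(v)/s_1\qquad\text{for all }v.
\]
Then \(D_i\) has local indices at most \(r_1\).
\end{lem}

\begin{proof}
Take \(C\) from Lemma \ref{lem:local}, and take \(c'\) and \(\vartheta\) from Lemma \ref{lem:values} with \(C'=aC\). Since \(\vartheta>0\), there is a multiple \(s_1\le d^c\) of \(a\) such that
\[
N_1:=c'e_{s_1}^{1-\vartheta}\le s_1/(4a^2C^3).
\]
Let \(f\colon Y\to X_i\) be a small \(\QQ\)-factorialization \cite{BCHM}, and let \(\rho\) be the index of \(f^*D_i\) at a closed point. For each \(j\in\ZZ/\rho\), take \(v_j\) and \(l_j\) from Lemma \ref{lem:local}. Then \(A_W(v_j)\le aC\) by \eqref{eq:izumi}. Since \(D\) is Cartier, \(aA_0(v_j)\) is an integer, so
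\[
a\varphi_i(v_j)\equiv l_jj/\rho\pmod\ZZ.
\]
Each class in \(\ZZ/\rho\) equals \(l_jj\) for at most \(\sum_{l\le C}l\le C^2\) indices \(j\). So the numbers \(a\varphi_i(v_j)\in\frac1\rho\ZZ\) take at least \(\rho/C^2\) values.

Let \(F\) be the divisor of a general section of \(\cL_{s_1}\otimes\cJ_{s_1}(t)\), so that \(v_j(F)=v_j(\cJ_{s_1}(t))\) for all \(j\). The hypothesis and \eqref{eq:multiplier} give
\[
v_j(F)\le s_1\varphi_i(v_j)\le v_j(F)+2aC.
\]
By Lemma \ref{lem:values}, the numbers \(a\varphi_i(v_j)\) lie in at most \(N_1\) intervals of length \(2a^2C/s_1\). Therefore
\[
\frac{\rho}{C^2}\le N_1\Bigl(1+\frac{2a^2C\rho}{s_1}\Bigr)\le N_1+\frac{\rho}{2C^2},
\]
and \(\rho\le2C^2N_1\le s_1\).

To descend to \(X_i\), take a Cartier divisor \(A\) on \(X_i\) such that \(D_i+A\) and \(D_i+A-K_i\) are ample. Apply Proposition \ref{prop:free} to \(f\), the divisor \(L=f^*(D_i+A)\), and the initial centre with \(x=1\). For each \(z\in X_i\) we find \(b\le r_1:=(3\nu(s_1))^{n+1}\) and a member of \(|b(D_i+A)|\) that misses \(z\). So \(bD_i\) is Cartier at \(z\).
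\end{proof}

We fix a multiple \(s\le d^c\) of \(a\) with \(s\ge2s_1\) and \(s>4a^2\nu(r_1)\).

\begin{lem}\label{lem:quiet}
Let \(0<2t'<t''\le1\) be rational numbers such that \(K+t'H\) is big and \(\cJ_s(t')=\cJ_s(t'')\). Then \([2t',t'']\subset(\lambda_{i+1},\lambda_i)\) for some \(i\), and \(D_i\) has local indices at most \(r_1\).
\end{lem}

\begin{proof}
There are finitely many thresholds greater than \(t'\), and the corresponding steps are birational because \(K+t'H\) is big. Let \(t\) be a rational number in \([2t',t'']\cap[\lambda_{i+1},\lambda_i]\). The function \(\ell_i(v,\cdot)\) is affine and nonincreasing. So \eqref{eq:sigma} gives
\[
\sigma_v(t)\le\varphi_i(v)=2\ell_i(v,t/2)-\ell_i(v,t)\le2\sigma_v(t/2)-\sigma_v(t).
\]
Since \(\cJ_s(t/2)=\cJ_s(t)\), it follows from \eqref{eq:multiplier} that
\begin{equation}\label{eq:close}
0\le\varphi_i(v)-\sigma_v(t)\le2A_W(v)/s.
\end{equation}
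By Lemma \ref{lem:K-index}, \(D_i\) has local indices at most \(r_1\).

Suppose that \(t=\lambda_{i+1}\). Then \eqref{eq:close} holds for both \(i\) and \(i+1\). For every \(v\) we get
\[
A_{i+1}(v)-A_i(v)\le\frac{2A_W(v)}{s}\le\frac{2aA_i(v)}{s}<\frac{A_i(v)}{2a\nu(r_1)},
\]
contrary to Proposition \ref{prop:jump}. So \([2t',t'']\) contains no threshold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thresholds}]
Put \(R:=r_1!\) and \(m:=h^0(\cL_s)\le d^c\), and define
\[
t_0:=1,\qquad t_{j+1}:=\frac12\Bigl(\frac{t_j}{dR}\Bigr)^{c_0}.
\]
Suppose that some threshold is less than \(t_m\). Then \(K+t_mH\) is big. The spaces \(H^0(\cL_s\otimes\cJ_s(t_j))\), \(0\le j\le m\), form a decreasing chain of \(m+1\) nonzero subspaces of an \(m\)-dimensional space. So two consecutive ones agree, and global generation gives \(\cJ_s(t_{j+1})=\cJ_s(t_j)\) for some \(j<m\).

By Lemma \ref{lem:quiet}, there is \(i\) such that \(\lambda_{i+1}<2t_{j+1}<t_j<\lambda_i\) and \(RD_i\) is Cartier. We have \(\lambda_{i+1}>0\), since some threshold is less than \(t_m\). Proposition \ref{prop:gap} now gives \(\lambda_{i+1}>2t_{j+1}\), a contradiction. Hence every threshold is at least \(t_m\), and
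\[
\log_2(1/t_m)\le(2c_0)^m\log_2(2dR)\le2^{d^c}.
\]
Proposition \ref{prop:numerator} bounds the number of steps.

If the program ends with a minimal model, we apply Lemma \ref{lem:quiet} to small \(t'\) and \(t''\), for which \(\cJ_s(t)\) has stabilized. This bounds the local indices on that model. The assertion for big \(K\) follows from Propositions \ref{prop:big} and \ref{prop:numerator}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniruled}]
The divisor \(K_X\) is not pseudo-effective, so the program ends with a fibration \(X_i\to Z_{i+1}\). By \cite{Kaw}, \(X_i\) is covered by contracted rational curves \(C\) with \(-K_i\cdot C\le2n\). For these curves \(H_i\cdot C\le2n/\lambda_{i+1}\). By \eqref{eq:ell}, on a common resolution the pullback of \(H_i\) exceeds that of \(H\) by an effective divisor. So the transform on \(X\) of a general \(C\) has degree at most \(2n/\lambda_{i+1}\).
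\end{proof}

\section{Section rings and the algorithm}\label{sec:algorithm}

In this section, we compute the whole program from sections on \(X\) of bounded degree. We fix an input as in Theorem \ref{thm:main} and a number \(\eps\in\{1/2,1/4,\dots\}\). An integer is \emph{small} if its absolute value is at most \((d/\eps)^c\), where \(c\) is computable from \(n\), \(a\) and the exponents chosen earlier. A rational number is small if its numerator and denominator are. The set \(\cT_\eps\) contains \(\eps\) and consists of small numbers.

\subsection{Computing sections}

For small \(p,q\ge0\), we can compute the spaces \(H^0(X,qD+pH)\) and their multiplication maps with a number of field operations that is polynomial in \(d/\eps\) for fixed \(N\) and \(a\). We recall why.

Let \(k[\mathbf{x}]\) be the coordinate ring of \(\PP^N\). Applying \(\Ext^{N-n}_{k[\mathbf{x}]}(-,k[\mathbf{x}])\) to the coordinate ring of \(X\) gives the canonical module, up to a shift. Applying it twice to a module of rank one on \(X\) gives the module of twisted global sections of its reflexive hull. In this way we find the ring \(\bigoplus_bH^0(X,bH)\) and an ideal \(I\) in it whose sheaf is a twist of \(\cO_X(D)\). The required spaces are graded pieces of the hulls of the powers \(I^q\), and multiplication is that of the ring.

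For each \(q\), this takes a bounded number of syzygy computations. In a fixed number of variables, the syzygies of a matrix are generated in degrees polynomial in its size and in the degrees of its entries \cite{Her}. So everything reduces to linear algebra of polynomial size.

\subsection{Presentations and tests}

For rational \(t\ge0\), write \(at=p/q\) in lowest terms and put
\[
L_t:=qD+pH,\qquad\cR_t:=\bigoplus_{b\ge0}H^0(X,bL_t).
\]
We use the same notation \(L_t\) on \(X_i\). By \eqref{eq:sections}, \(\Proj\cR_t\) is \(X_i\) for \(\lambda_{i+1}<t<\lambda_i\), and it is \(Z_{i+1}\) for \(t=\lambda_{i+1}>0\).

\begin{lem}\label{lem:koszul}
Let \(L\) and \(M\) be \(\QQ\)-Cartier Weil divisors on \(X_i\) such that \(M+bL-K_i\) is nef and big for all \(b\ge b_0\). Let \(g_1,\dots,g_m\) be sections of multiples of \(L\), of degrees between \(1\) and \(e\), without common zeros. Then the \(p\)-th Koszul homology of \(g_1,\dots,g_m\) on \(\bigoplus_bH^0(X_i,M+bL)\) vanishes in degrees \(b\ge b_0+(n+p+1)e\).
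\end{lem}

\begin{proof}
Consider the Koszul complex of sheaves whose \(q\)-th term is
\[
\mathcal{K}_q=\bigoplus_{j_1<\dots<j_q}\cO_{X_i}\bigl(M+(b-\deg g_{j_1}-\dots-\deg g_{j_q})L\bigr).
\]
It is exact, because near each point multiplication by some \(g_j\) is invertible. So the complex of global sections is exact at the \(p\)-th place if \(H^j(\mathcal{K}_{p+1+j})=0\) for \(1\le j\le n\). In the stated range, this follows from the Kawamata--Viehweg theorem for \(\QQ\)-Cartier Weil divisors on klt pairs.
\end{proof}

\begin{lem}\label{lem:ring}
Suppose that \(\lambda_i>\eps\). Let \(t\) be a small number with \(\lambda_{i+1}\le t<\lambda_i\). If \(t=0\), assume that \(K\) is big.
\begin{enumerate}
\item There is a small \(e\) such that the elements of \(\cR_t\) of degrees \(1,\dots,e\) have no common zero on \(X_i\).
\item The ring \(\cR_t\) has generators and relations of small degree, and we can compute a presentation in polynomial time.
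\item We can decide in polynomial time whether given homogeneous elements of \(\cR_t\) of small positive degree have a common zero on \(X_i\).
\end{enumerate}
\end{lem}

\begin{proof}
If \(t>0\), then \(xL_t-K_i\) is ample for a small \(x\), since \(\lambda_i\) is small or infinite. If \(t=0\), then \(2L_t-K_i\) is nef and big, and \(L_t\) is semi-ample by the base point free theorem; we put \(x=2\). The local indices on \(X_i\) are small by Lemma \ref{lem:index}. So (1) follows from Proposition \ref{prop:free}.

By Lemma \ref{lem:koszul} with \(M=0\) and \(p=0\), the ring is generated in degrees at most \(e_1:=x+(n+1)e\). Apply the lemma again, with \(p=1\), to bases of the pieces of degrees \(1,\dots,e_1\). We find that the relations are generated in degrees at most \(e_2:=x+(n+2)e_1\). Hence the multiplication table in total degrees at most \(e_2\) is a presentation, which proves (2).

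For (3), let the given elements have degrees at most \(e'\), and put \(b':=x+(n+1)e'\). If they have no common zero, the ideal they generate contains the pieces of degrees \(b',\dots,b'+e\), by Lemma \ref{lem:koszul}. The converse holds because these pieces contain a power of each element in (1). This condition is checked by linear algebra.
\end{proof}

\begin{lem}\label{lem:tests}
Let \(t>\eps\) be a small number with \(\lambda_{i+1}<t<\lambda_i\).
\begin{enumerate}
\item For \(t'\in\cT_\eps\cup\{0\}\) with \(t'<t\), there is a polynomial time \emph{nef test}. If it succeeds, then \(K_i+t'H_i\) is nef. The converse holds if \(t'>0\) or \(K\) is big.
\item For a small positive integer \(R\), we can decide in polynomial time whether \(RD_i\) is Cartier.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{prop:numerator}, the distances from \(t\) to \(\lambda_i\) and to \(\lambda_{i+1}\) are at least the reciprocal of a small integer. Put \(L:=L_t\).

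(1) Choose a small \(m\) such that \(M:=mL-L_{t'}\) has slope in \((t,\lambda_i)\). Let \(e\) be a small bound that is valid in Lemma \ref{lem:ring}(1) for this slope, and for \(t'\) whenever that lemma applies to \(t'\). We test whether the products
\[
H^0(X,bL_{t'})\cdot H^0(X,bM)\subset\cR_t\qquad(1\le b\le e^2)
\]
have no common zero on \(X_i\). If so, \(L_{t'}\) is semi-ample on \(X_i\). The converse follows from Lemma \ref{lem:ring}(1), by raising two nonvanishing sections to a common degree.

(2) Choose a small \(b_0\) such that, for \(b\ge b_0\), the divisors \(bL\pm RD\) and \(bL\pm RD-K\) are positive multiples of divisors \(K+uH\) with \(\lambda_{i+1}<u<\lambda_i\). We test whether the products
\[
H^0(X,bL+RD)\cdot H^0(X,bL)\cdot H^0(X,bL-RD)\subset\cR_t\qquad(b_0\le b\le b_2)
\]
have no common zero on \(X_i\), where \(b_2\) is specified below. If so, then at each point both \(bL\) and \(bL+RD_i\) are Cartier for some \(b\), and \(RD_i\) is Cartier.

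Conversely, suppose that \(RD_i\) is Cartier. Let \(e\) and \(e_1\) be as in the proof of Lemma \ref{lem:ring}. Let \(y\in X_i\), and let \(\rho\le e\) be the index of \(L\) at \(y\). The degrees of the elements of \(\cR_t\) that do not vanish at \(y\) form a semigroup generated by integers at most \(e_1\). By Serre's theorem it contains all large multiples of \(\rho\). So it contains all multiples of \(\rho\) that are at least \(e_1^2\).

For large and divisible \(b\), the divisors \(bL\pm RD_i\) have sections that do not vanish at \(y\). By Lemma \ref{lem:koszul} with \(p=0\), this is already so for some degrees \(b_\pm\) between \(b_0\) and \(b_0+(n+1)e\). These degrees are multiples of \(\rho\). Hence one of the above products does not vanish at \(y\), provided that we take \(b_2:=b_0+(n+2)e+e_1^2\).
\end{proof}

\subsection{The minimal model program}

The preceding results combine into Algorithm \ref{algo:MMP}.

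\begin{algorithm}[H]
\raggedright
\caption{The minimal model program with scaling}
\label{algo:MMP}

\textbf{Input:} A klt pair \((X,\Delta)\) and integers \(a\) and \(d\) as in Theorem \ref{thm:main}.

\textbf{Output:} The thresholds \(\lambda_i\) and presentations of the varieties \(X_i\) and \(Z_i\), ending with a minimal model or a Fano fibration.

\textbf{Procedure:}
\begin{enumerate}
\item Put \(\eps=1/2\).
\item\label{step:start} List \(\cT_\eps\). Put \(i=0\) and \(t=1+\max\cT_\eps\).
\item\label{step:scan} Record \(X_i=\Proj\cR_t\). Find the least \(t'\in\cT_\eps\) with \(t'<t\) that passes the nef test. If \(t'=\eps\), go to Step \ref{step:stop}.
\item\label{step:wall} Record \(\lambda_{i+1}=t'\) and \(Z_{i+1}=\Proj\cR_{t'}\). Let \(t\) be the midpoint of \(t'\) and the next smaller element of \(\cT_\eps\). If \(\cR_t\) is zero in all positive degrees up to the bound of Lemma \ref{lem:ring}(1), return the recorded data, which end with a fibration. Otherwise increase \(i\) by one and go to Step \ref{step:scan}.
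\item\label{step:stop} Return the recorded data, which end with the minimal model \(X_i\), if one of the following holds:
\begin{enumerate}
\item the nef test succeeds for \(t'=0\);
\item \(RD_i\) is Cartier for some integer \(R\ge1\) with \(\eps\le(\bar\lambda_i/(dR))^{c_0}\).
\end{enumerate}
Otherwise halve \(\eps\) and go to Step \ref{step:start}.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first check correctness. By Proposition \ref{prop:numerator}, the number \(t\) in Step \ref{step:scan} satisfies \(\lambda_{i+1}<t<\lambda_i\). By Lemma \ref{lem:tests}(1), that step finds \(t'=\max\{\eps,\lambda_{i+1}\}\). If the step at \(\lambda_{i+1}\) is birational, the ring tested in Step \ref{step:wall} has a nonzero element in the tested range, by Lemma \ref{lem:ring}(1). If the step is a fibration, then \(K_i+tH_i\) is negative on its fibres, and the ring is zero in positive degrees by \eqref{eq:sections}. In Step \ref{step:stop} we have \(\lambda_{i+1}\le\eps\). Either condition there implies \(\lambda_{i+1}=0\): the first by Lemma \ref{lem:tests}(1), and the second by Proposition \ref{prop:gap}.

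By Lemmas \ref{lem:ring} and \ref{lem:tests}, one pass with a given \(\eps\) takes at most \((d/\eps)^c\) operations, with \(c=c(N,a)\). The program is finite by Theorem \ref{thm:thresholds}, and once \(\eps<\lambda\) a pass finds all its steps. In the case of a fibration, the algorithm then stops. In the case of a minimal model, it stops at the latest when also \(\eps\le(\lambda/(dR))^{c_0}\). This proves (2).

If \(K\) is big, then \(\lambda\ge d^{-c}\) by Proposition \ref{prop:big}, and the first condition in Step \ref{step:stop} holds as soon as \(\eps<\lambda\). This proves (1). Finally, Theorem \ref{thm:thresholds} gives \(1/\lambda\le2^{2^{d^c}}\) and \(R\le\lceil d^c\rceil!\), so (3) follows from (2).
\end{proof}

\begin{rem}\label{rem:input}
The integer \(a\) is found by testing reflexive powers for invertibility, as in \cite[Section 3]{Yas}. For a log smooth pair, \(d\) is read off from degrees. In general it is obtained from a constructive resolution \cite{BM} over the algebraic closure of \(k\), which is computable by \cite{Rab}. The cost of this preparation is not included in Theorem \ref{thm:main}.

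If \(X\) is normal and irreducible but not geometrically integral, as is allowed in \cite{Yas}, then its geometric components are conjugate and have the same thresholds. The algorithm applies after the degree-zero parts of the rings are replaced by \(k\). The graphs of the morphisms, which are the output format of \cite{Yas}, can be recovered from our output by elimination.
\end{rem}

\begin{rem}\label{rem:open}
We do not know whether \(\lambda_i\ge d^{-c}\) holds for all pairs, and we have no example against it. The double exponential arises because Proposition \ref{prop:gap} raises \(1/\lambda_i\) to a fixed power, and this is repeated up to \(d^c\) times. A lower bound for \(\lambda_{i+1}/\bar\lambda_i\) by a power of \(1/(dR)\) alone would give a single exponential bound, by the same proof. A polynomial bound would need a further idea, because both the global index \(R\) and the pigeonhole argument over \(d^c\) ranges already cost an exponential.
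\end{rem}

\end{document}
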